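# Embedded solutions to the generalized curve shortening flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider closed embedded plane curves moving with normal speed $|\kappa|^{\alpha-1}\kappa$. For $\alpha=1$, Grayson's theorem says that such a curve becomes convex before it disappears. For other exponents the equation is degenerate or singular at inflection points, and it has been an open problem whether the theorem remains true, even for the affine flow $\alpha=1/3$. We prove that it is true for every $\alpha>0$. Consequently every smooth embedded closed curve shrinks to a round point if $\alpha>1/3$, and to an elliptical point if $\alpha=1/3$. The main step shows that a thin solution, convex or not, has concave width. This makes X.-J. Wang's width estimate for convex solutions available.

## 1. Introduction

Let $\alpha>0$. A family of closed plane curves $\Gamma_t=\partial\Omega_t$ moves by the generalized curve shortening flow if
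$$\partial_tX\cdot\nu=-\Phi(\kappa),\qquad \Phi(\kappa)=|\kappa|^{\alpha-1}\kappa, \tag{1.1}$$
where $\nu$ is the outer normal and $\kappa$ is the curvature, positive on circles. For a graph $y=u(x,t)$ the equation reads
$$u_t=\Phi(u_{xx})(1+u_x^2)^{(1-3\alpha)/2}. \tag{1.2}$$
The case $\alpha=1$ is the curve shortening flow. The case $\alpha=1/3$ is the affine invariant flow [18], which is widely used in image processing.

Convex solutions are well understood. They shrink to round points when $\alpha=1$ (Gage and Hamilton [11]), and more generally when $\alpha>1/3$ (Andrews [2,3]). When $\alpha=1/3$ they shrink to elliptical points [1,18].

For $\alpha=1$, Grayson [12] proved that every embedded closed curve becomes convex. Other proofs are in [4,13,14], and extensions to uniformly parabolic speeds are due to Angenent [5], Oaks [16], and Chou and Zhu [9]. These results do not cover (1.1) for $\alpha\ne1$, since $\Phi'(0)$ is then zero or infinite. For $\alpha=1/3$, Angenent, Sapiro and Tannenbaum [6] proved that an embedded curve shrinks to a point and that its total curvature tends to $2\pi$. This leaves open whether the inflection points disappear, and what the limiting shape is. As far as we know, Grayson's theorem has not been established for any $\alpha\neq1$. Here we prove it for all exponents.

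By a *solution* we mean a family of embedded closed curves which, for $t>0$, is locally a graph satisfying (1.2) with $u_t,u_x,u_{xx}$ continuous. We also require that the curvature stays bounded and $\Gamma_t\to\Gamma_0$ in $C^1$ as $t\to0$. Throughout, $\alpha>0$ is arbitrary and $\Gamma_0$ is a smooth embedded closed curve, possibly with infinitely many inflection points. We write $[0,T)$ for the maximal interval of existence.

**Theorem 1.1.** *There is $t_0<T$ such that $\Gamma_t$ is convex for all $t\in[t_0,T)$. As $t\to T$, the curve shrinks to a point.*

Combining this with the convex theory, we obtain

**Corollary 1.1.** *After rescaling about the final point to constant area, $\Gamma_t$ converges to a circle if $\alpha>1/3$, and to an ellipse if $\alpha=1/3$.*

Theorem 1.1 rests on the next two results.

**Theorem 1.2.** *There is $\delta\in(0,1)$, depending only on $\Gamma_0$ and $\alpha$, with the following property. Let $t_1,t_2\in(0,T)$, $p\in\Gamma_{t_1}$ and $q\in\Gamma_{t_2}$. Suppose that $|t_1-t_2|$, $|p-q|$ and $|\nu(p)+\nu(q)|$ are less than $\delta$, and that $\kappa(q)<0$. Then*
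$$\kappa(p)\ge(1+\delta)|\kappa(q)|. \tag{1.3}$$

**Theorem 1.3.** *The solution exists and is unique, $T$ is finite, and the inradius of $\Omega_t$ tends to zero as $t\to T$. Moreover there is $r_0>0$ such that, for all $t<T$,*
$$(X-p)\cdot\nu(p)\le\frac{|X-p|^2}{2r_0}\qquad\forall\ p\in\Gamma_t,\ X\in\overline\Omega_t. \tag{1.4}$$

Inequality (1.4) says that $\Gamma_t$ has exterior tangent discs of radius $r_0$. A small curve of bounded eccentricity is therefore almost convex. The difficulty lies in curves which become long and thin.

To treat these we use the idea of X.-J. Wang [21, §2], who studied ancient convex solutions of the mean curvature flow. The width $w=u_+-u_-$ of a convex region $\{u_-<y<u_+\}$ is concave. If the region has length $D$ and thickness $W\ll D$, its long sides have curvature of order $W/D^2$ on average. So the width hardly changes while the length changes by a fixed factor, and this can be iterated over scales. Our regions are not convex, but Theorem 1.2 yields the substitute
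$$|u_\pm''|\le-Cw''. \tag{1.5}$$
Thus the width is still concave, and it controls the bending of both sides. For $\alpha\ge1/2$, Wang's iteration, run forward in time, shows that the curve cannot stay thin. For $\alpha<1/2$ the iteration breaks down, because the ends of a thin curve recede too slowly. In that case (1.3) and (1.5) show that the curve lives long enough for fast diffusion to remove its concave arcs.

Theorem 1.2 is proved by following the intersections of the solution with a similar copy of itself. The argument is in the spirit of Angenent's intersection theory [5] and Grayson's $\delta$-whisker lemma [12]. Theorem 1.3 uses Huisken's distance comparison [14], with a profile which also bounds the curvature, as in Andrews and Bryan [4]. We apply it to each side of the curve separately, on a covering space, where a time-independent profile works for every $\alpha$.

Theorems 1.3 and 1.2 are proved in Sections 2 and 3. Section 4 contains the width estimates, and Section 5 the proof of Theorem 1.1. In Section 6 we deduce Corollary 1.1 and state some questions.

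*Related developments.* Wang's method has been extended, for convex solutions, to powers of the curvature by Chen [8] and to fully nonlinear speeds by Sheng and Zhu [19]. Bao and Sarnataro [7] recently treated the Gage–Hamilton–Grayson theorem for curves with free boundary, with $\alpha=1$.

## 2. Chord-arc estimates and proof of Theorem 1.3

Fix a smooth odd function $\Phi_1$ with $\Phi_1'>0$ and $\Phi_1(\kappa)=\Phi(\kappa)$ for $|\kappa|\ge1$. Put $\Phi_\varepsilon(\kappa)=\varepsilon^\alpha\Phi_1(\kappa/\varepsilon)$. Then $\Phi_\varepsilon=\Phi$ for $|\kappa|\ge\varepsilon$, and $|\Phi_\varepsilon-\Phi|\le\varepsilon^\alpha$ everywhere.

Let $\Gamma^\varepsilon_t$ be the evolution of $\Gamma_0$ with speed $\Phi_\varepsilon(\kappa)$. This flow is strictly parabolic, so it is smooth as long as its curvature is bounded. Its length decreases. We fix a number $L$ greater than the length of $\Gamma_0$.

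We start with an elementary inequality.

**Lemma 2.1.** *Given $\theta_0\in(0,\pi/2)$, there are $N\ge1$ and $\eta_0\in(0,1)$ with the following property. Let $0<\vartheta<\theta_0$, $0<\eta\le\eta_0\vartheta$ and $g=(1-\vartheta/\theta_0)^N$. If $a,b\le\tan\vartheta+g\vartheta$ and $a+b\le4g\vartheta$, then*
$$\tan\vartheta\,[\Phi_\eta(a)+\Phi_\eta(b)]<(2\vartheta)^{1+\alpha}. \tag{2.1}$$

*Proof.* Since $g\le1-\vartheta/\theta_0$, the left side is at most
$$2\tan\vartheta\,\Big(\tan\vartheta+\vartheta-\frac{\vartheta^2}{\theta_0}\Big)^\alpha=(2\vartheta)^{1+\alpha}\Big(1-\frac{\alpha\vartheta}{2\theta_0}+O(\vartheta^2)\Big).$$
This proves (2.1) for $\vartheta\le\vartheta_1$, where $\vartheta_1>0$ is independent of $N$ and $\eta_0$.

For $\vartheta\ge\vartheta_1$ we may assume $a>0$. Then $a\le\tan\theta_0+2$ and
$$\Phi_\eta(a)+\Phi_\eta(b)\le\Phi(a)-\Phi(a-4g\vartheta)+2\eta^\alpha .$$
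The right side tends to zero uniformly as $N\to\infty$ and $\eta_0\to0$. $\square$

**Lemma 2.2.** *For every $r>0$ there are $r',\varepsilon'>0$, depending only on $r,L,\alpha$, such that the following holds for $\varepsilon<\varepsilon'$. Suppose $\Gamma_t^\varepsilon$ is smooth and embedded for $t\in[t_1,t_2]$, and $\Gamma^\varepsilon_{t_1}$ has interior and exterior tangent discs of radius $r$ at every point.*

*(i) The curves have exterior tangent discs of radius $r'$ for all $t\in[t_1,t_2]$.*

*(ii) If they all enclose a fixed disc $B_r(z_0)$, they also have interior tangent discs of radius $r'$.*

*Proof.* In case (i) let $U$ be the closed exterior of the curve. In case (ii) let $U$ be the closed interior with $z_0$ removed. Denote by $k$ the curvature with respect to the normal pointing into $U$. The curve lifts to a single line in the universal cover of $U$. For $p,q$ on this line, let $\ell$ be the arclength between them, and let $d$ be their intrinsic distance in the cover.

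Choose $\theta_0\in(1/2,\pi/2)$ with $L\cos\theta_0<r/4$, and take $N$ from Lemma 2.1. Separation of variables gives a smooth function $\vartheta$, increasing from $0$ to $\theta_0$ on $[0,\infty)$, with
$$\ell\vartheta'(\ell)=\vartheta(1-\vartheta/\theta_0)^N,\qquad \vartheta'(0)=K/2 .$$
Changing $K$ only rescales $\ell$. For $\sigma\ge0$ put
$$\psi_\sigma(\ell)=\int_0^{\min(\ell,L)}\cos\vartheta(\zeta+\sigma)\,d\zeta .$$
Take $K$ so large that $\psi_0(L)<r/2$ and $\vartheta(\ell)\ge\ell/2r$ on $[0,r]$.

*Claim:* $d\ge\psi_0(\ell)$ for all $t\in[t_1,t_2]$.

Consider first $t=t_1$. If $\ell\le r$, then $d\ge2r\sin(\ell/2r)\ge\psi_0(\ell)$. If $\ell\ge r$, then $d\ge r/2$. Indeed, a shorter path stays in the collar of width $r/2$, where the nearest point projection at most doubles lengths.

Now fix $\sigma>0$ and let $Z=d-\psi_\sigma(\ell)$ for $p\ne q$. This function is positive at $t_1$. It is positive for small $\ell$, because $\psi_\sigma'(0)<1$. It is positive for large $\ell$, because a path from $p$ to $q$ then winds many times around the hole of $U$. So if $Z$ is not always positive, by periodicity it has a first zero $(p,q,t)$.

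A shortest path from $p$ to $q$ exists; in case (ii) it is too short to approach $z_0$. If it met the curve at an intermediate point, we would have
$$d\ge\psi_\sigma(\ell_1)+\psi_\sigma(\ell_2)>\psi_\sigma(\ell_1+\ell_2)\ge\psi_\sigma(\ell),$$
where $\ell_1,\ell_2$ are the arclengths from that point to $p$ and $q$. Hence the path is a straight chord. Together with the arc $pq$ it bounds a topological disc in $U$, and in particular $\ell<L$.

Write $\vartheta=\vartheta(\ell+\sigma)$. The first variations in $p$ and $q$ show that both corner angles of this disc equal $\vartheta$. Thus the chord is transversal to the curve, $d$ is locally the Euclidean distance, and $\int_p^qk\,ds=2\vartheta$.

We take the second variation first in one endpoint, and then in both endpoints moving apart with equal speed. This gives
$$k_p,\ k_q\le\frac{\sin\vartheta}{d}+\vartheta',\qquad k_p+k_q\le4\vartheta' .$$
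Since $d\ge\ell\cos\vartheta$ and $\ell\vartheta'\le g\vartheta$, the numbers $a=\ell k_p$ and $b=\ell k_q$ satisfy the hypotheses of Lemma 2.1.

The average $\bar k=2\vartheta/\ell$ has a positive lower bound depending only on $r,L,\alpha$. So for small $\varepsilon$ we have $\eta:=\varepsilon\ell\le\eta_0\vartheta$ and $\varepsilon\le\alpha\bar k/(1+\alpha)$. The latter implies
$$k\Phi_\varepsilon(k)\ge\bar k^{1+\alpha}+(1+\alpha)\bar k^\alpha(k-\bar k)\qquad\forall\ k\in\mathbf R .$$
Indeed, this follows from convexity for $k\ge\varepsilon$, and the right side is nonpositive for $k\le\varepsilon$. Therefore
$$\begin{aligned}Z_t&=-\sin\vartheta\,[\Phi_\varepsilon(k_p)+\Phi_\varepsilon(k_q)]+\cos\vartheta\int_p^qk\Phi_\varepsilon(k)\,ds\\&\ge\ell^{-\alpha}\cos\vartheta\,\big\{(2\vartheta)^{1+\alpha}-\tan\vartheta\,[\Phi_\eta(a)+\Phi_\eta(b)]\big\}>0 .\end{aligned}$$
This is impossible at a first zero. Letting $\sigma\to0$ proves the claim.

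Near a point where $k>0$ we have $d=\ell-k^2\ell^3/24+o(\ell^3)$, while $\psi_0=\ell-K^2\ell^3/24+o(\ell^3)$. Hence $k\le K$.

Let $r'=\min(K^{-1}\cos\theta_0,r/4)$. Suppose the largest tangent disc at $p$ on the side of $U$ has radius $\rho<r'$. As $k<1/\rho$, the disc touches the curve at a second point $q$. The chord $pq$ lies in $U$ and cuts off a topological disc with equal corner angles $\beta$. Then $2\beta=\int_p^qk\,ds\le K\ell$, and
$$2\rho\sin\beta=d\ge\ell\cos\theta_0\ge2\beta K^{-1}\cos\theta_0 .$$
This contradicts $\rho<r'$. $\square$

*Proof of Theorem 1.3.* We prove uniqueness first. Given two solutions with the same initial curve, let $\omega(t)$ be the largest distance from a point of the second to the first. While $\omega$ is small, comparison with a parallel curve at a farthest point gives
$$\omega'\le\max\big|\Phi(\kappa)-\Phi\big(\kappa/(1\pm\omega\kappa)\big)\big|\le C\omega .$$
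Hence $\omega\equiv0$.

For existence, let $T$ be the supremum of all $t_1$ with the following property: for some $r>0$ and all small $\varepsilon$, the curves $\Gamma^\varepsilon_t$, $t\le t_1$, have tangent discs of radius $r$ on both sides. Comparison with a large circle gives $T<\infty$.

On such an interval $[0,t_1]$ put $V=\Phi_\varepsilon(\kappa)$ and $\Psi(\kappa)=\int_0^\kappa\Phi_\varepsilon$. We have $\kappa_t=V_{ss}+\kappa^2V$ and $\partial_t\,ds=-\kappa V\,ds$. Also $\kappa^2\Phi_\varepsilon'$ is bounded independently of $\varepsilon$. Hence
$$\frac d{dt}\int\Psi\,ds\le C-\int V_s^2\,ds,$$
$$\frac d{dt}\int V_s^2\,ds=-2\int\Phi_\varepsilon'V_{ss}(V_{ss}+\kappa^2V)\,ds+\int\kappa VV_s^2\,ds\le C+C\int V_s^2\,ds .$$
It follows that $\int V_s^2\,ds\le C/t$. So for $t>0$ the curvatures are equicontinuous in space. They are also equicontinuous in time, by interpolation, because the speed is bounded. Every limit as $\varepsilon\to0$ is therefore a solution. By uniqueness,
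$$\Gamma_t^\varepsilon\to\Gamma_t\quad\text{in }C^2,\text{ locally uniformly for }t\in(0,T). \tag{2.2}$$

Lemma 2.2(i) with $t_1=0$ gives (1.4). Finally, suppose $\Omega_t$ contains a disc $B_{3\rho}(z_0)$. By comparison with circles, the approximating curves enclose $B_\rho(z_0)$ for a further time $c\rho^{1+\alpha}$. Lemma 2.2 then gives $T\ge t+c\rho^{1+\alpha}$. Thus $T>0$ and the inradius tends to zero at $T$, so $T$ is maximal. $\square$

**Remark 2.1.** By parabolic regularity, the solution is smooth where $\kappa\ne0$. The comparison principle holds, since it uses only the monotonicity of $\Phi$. In particular, the convex hull of $\Omega_t$ decreases in $t$.

## 3. Proof of Theorem 1.2

We parametrize closed curves counterclockwise with period $1$. We denote by $\theta$ a continuous tangent angle, so that $\theta_s=\kappa$ and $\theta$ increases by $2\pi$ over a period.

*Proof of Theorem 1.2.* Suppose (1.3) fails for a small $\delta$.

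*Step 1.* Let $\lambda=(1+\delta)^{-1}$. Let $S$ be the orientation preserving similarity of ratio $\lambda$ which sends $q$ to $p$, and the direction $\nu(q)$ to $-\nu(p)$. Then
$$\widetilde\Gamma_t=S\big(\Gamma_{t_2+\lambda^{-1-\alpha}(t-t_1)}\big)$$
is a solution. At time $t_1$ it is tangent to $\Gamma_{t_1}$ at $p$, with opposite normal, and there
$$\kappa+\tilde\kappa<0. \tag{3.1}$$

We replace $\Gamma$ by $\Gamma^\varepsilon$, and use $\Gamma^{\lambda\varepsilon}$ in the definition of $\widetilde\Gamma$. We obtain two smooth flows $X(\xi,t)$ and $\widetilde X(\zeta,t)$ with the same speed function $\Phi_\varepsilon$. Put
$$F(\xi,\zeta,t)=X(\xi,t)-\widetilde X(\zeta,t),\qquad\Delta(\xi,\zeta,t)=\tilde\theta(\zeta,t)-\theta(\xi,t).$$
Since $\tilde\kappa\ne0$ at the tangency, (2.2) gives a point $P=(\xi_*,\zeta_*,t_*)$ at which the normals are opposite, (3.1) holds, and $z:=F(P)$ is as small as we wish.

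Let $t_-$ be the first time at which both flows are defined. If $\delta$ is small, then near $t_-$ both curves are $C^1$-close to $\Gamma_0$. Choose their parametrizations and tangent angles close to those of $\Gamma_0$. Since $\Gamma_0$ is embedded, $F(\xi,\zeta,t)=z$ with $t$ near $t_-$ implies
$$|\zeta-\xi-j|<\tfrac14\quad\text{and}\quad|\Delta-2\pi j|<\pi\quad\text{for some integer }j. \tag{3.2}$$
This is the only smallness condition on $\delta$. Adding an integer to $\zeta_*$, we may assume $\Delta(P)=\pi$.

*Step 2.* The Jacobian of $(F,\Delta)$ at $P$ is a nonzero multiple of
$$(\kappa+\tilde\kappa)\big(\Phi_\varepsilon(\kappa)+\Phi_\varepsilon(\tilde\kappa)\big)\ne0 .$$
By Sard's theorem we may move $P$ slightly within $\{\Delta=\pi\}$, so that $z$ is a regular value of $F$. Let $\mathcal C$ be the component of the smooth curve $\{F=z\}$ through $P$.

The critical points of $t$ on $\mathcal C$ are the tangencies between the first curve and the translate of the second by $z$. At such a point, write both curves as graphs over the common tangent, and let $v(x,t)$ be their difference. Then $v=v_x=0$, and $v_t\ne0$ because $z$ is a regular value. As $\Phi_\varepsilon$ is odd, both graphs solve the same equation. Hence $v_{xx}$ has the same sign as $v_t$, and $t$ has a strict local maximum on $\{v=0\}$.

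Between two local maxima there would be a local minimum. So $P$ is the only critical point, and $\mathcal C\setminus\{P\}$ consists of two branches on which $t$ decreases. By compactness modulo $\mathbf Z^2$, these are graphs $(\xi_i(t),\zeta_i(t))$, $i=1,2$, over the whole interval $(t_-,t_*)$. On them the intersections are transversal, that is, $\Delta\notin\pi\mathbf Z$.

*Step 3.* In arclength parameters, the tangent to $\mathcal C$ at $P$ is $\partial_\zeta-\partial_\xi$. The derivative of $\Delta$ in this direction is $\kappa+\tilde\kappa<0$. Call the branch leaving in this direction the first. Then
$$0<\Delta<\pi\ \text{ on the first branch},\qquad\pi<\Delta<2\pi\ \text{ on the second}, \tag{3.3}$$
and near $P$,
$$\xi_1<\xi_2,\qquad\zeta_1>\zeta_2 . \tag{3.4}$$

These inequalities persist. If one of them became an equality, embeddedness would imply that the branches agree modulo $\mathbf Z^2$ at that time. By transversality they would agree modulo $\mathbf Z^2$ at all times, which is false near $P$.

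Near $t_-$, however, (3.2) and (3.3) give $\zeta_1-\xi_1<1/4$ and $\zeta_2-\xi_2>3/4$. This contradicts (3.4). $\square$

The same reasoning lets us follow a point of negative curvature backward in time.

**Lemma 3.1.** *Let $O\in\mathbf R^2$, and let $p\in\Gamma_{t_1}$ satisfy $\kappa(p)<0$. Then for $0<t<t_1$,*
$$\min_{\Gamma_t}\,(X-O)\cdot\nu\le(p-O)\cdot\nu(p).$$

*Proof.* By (2.2) it suffices to consider $\Gamma^\varepsilon$. Moving $p$ slightly, we may assume that $\theta(p)$ is a regular value of $\theta(\xi,t)$. At a critical point of $t$ on this level curve, we have $\theta_s=0$ and $\theta_t=\Phi_\varepsilon'(0)\theta_{ss}\ne0$. So every critical point is a strict local maximum.

The branch descending from $p$ therefore meets no critical point, and reaches all earlier times. Along it $\kappa<0$ and $\nu$ is constant. Hence $\frac d{dt}(X-O)\cdot\nu=-\Phi_\varepsilon(\kappa)>0$. $\square$

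## 4. Width estimates for thin solutions

From now on, $c$ and $C$ denote positive constants depending only on $\Gamma_0$ and $\alpha$, unless otherwise stated. We write $A\approx B$ if $cB\le A\le CB$.

Let $D=D(t)$ be the diameter of $\Omega_t$. We call coordinates *adapted* at time $t$ if $(0,0)$ and $(D,0)$ lie on $\Gamma_t$. We choose such coordinates for each $t$, and put $W=W(t)=\max_{\Gamma_t}|y|$.

### 4.1. Concavity of the width

**Lemma 4.1.** *There is $\mu>0$ with the following property. Let $0<a\le\mu$, $H=\mu a$, and $Q=J\times[-H,H]$ in some Cartesian coordinates, where $J$ is a compact interval. Suppose $\overline\Omega_t$ meets $Q$ but not its horizontal sides. Suppose also that, for every $x_0\in J$, it meets both rectangles $\{a/2\le\pm(x-x_0)\le2a,\ |y|\le H\}$.*

*Then $\Omega_t\cap Q=\{u_-<y<u_+\}$, where $|u_\pm'|\le\delta/10$, and $w=u_+-u_-$ satisfies (1.5) on $J$. Moreover, there is an affine function $l$ such that*
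$$|u_\pm-l|\le Cw,\qquad|u_\pm'-l'|\le\frac{C\max w}{\operatorname{dist}(x,\partial J)} . \tag{4.1}$$

*Proof.* Let $p\in\Gamma_t\cap Q$, and apply (1.4) to a point of each rectangle. We get $|\nu_1(p)|\,a/2\le2H+Ca^2$, so $|\nu_1|\le C\mu$. Hence, for small $\mu$, the set $\Gamma_t\cap Q$ is a union of graphs over $J$ with slopes at most $\delta/10$. At a point with upward normal, the exterior disc covers the part of $Q$ directly above that point. So there are exactly two graphs.

If both curvatures at $x$ are nonnegative, then $-w''=|u_+''|+|u_-''|$. Otherwise suppose that the lower graph, say, has negative curvature. Theorem 1.2 and the slope bound give
$$-u_+''\ge(1+\delta/2)|u_-''| .$$
Thus $-w''\ge\frac\delta3|u_+''|\ge\frac\delta3|u_-''|$, which proves (1.5).

Let $l$ agree with $u_-$ at the ends of $J$. By (1.5), the functions $w$ and $Cw\pm(u_--l)$ are concave, and they are nonnegative at the ends of $J$. This gives (4.1). $\square$

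We need a fact about sets of positive reach, from [10, §4] and [17]. Note that (1.4) means that $\overline\Omega_t$ has reach at least $r_0$.

**Proposition 4.1.** *A Hausdorff limit of compact sets of reach at least $r_0$ has reach at least $r_0$. A compact connected planar set with positive reach and empty interior is a point, a simple $C^1$ arc, or a simple closed $C^1$ curve.*

**Lemma 4.2.** *$W(t)\to0$ as $t\to T$.*

*Proof.* Let $\Sigma$ be the Hausdorff limit of $\overline\Omega_{t_j}$, where $t_j\to T$. It suffices to show that $\Sigma$ is a point or a segment.

If $\Sigma$ contained a disc, then by (1.4) a smaller disc would lie in $\Omega_{t_j}$ for large $j$. This contradicts Theorem 1.3. So if $\Sigma$ is not a point, it is a $C^1$ curve by Proposition 4.1.

Near any point of $\Sigma$ other than an endpoint, Lemma 4.1 applies for large $j$, in a fixed small rectangle aligned with the tangent. There $\max w\to0$, so $\Sigma$ is locally straight by (4.1). Hence $\Sigma$ is a segment. $\square$

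If $t$ is close to $T$ and $D/W$ is large, Lemma 4.1 therefore applies in adapted coordinates, with
$$a=2W/\mu,\qquad J=[a,D-a]. \tag{4.2}$$

**Lemma 4.3.** *For each $\gamma\in(0,1/2]$ there is $c_\gamma>0$ with the following property. Suppose $t$ is close to $T$ and $D/W$ is large, depending on $\gamma$. Then for every $x_0\in[\gamma D,(1-\gamma)D]$, the region $\Omega_t$ contains a rectangle*
$$[x_0-c_\gamma D,\ x_0+c_\gamma D]\times[y_0,\ y_0+c_\gamma W].$$

*Proof.* Let $\bar w=\max_Jw$. At $x=2a$, (4.1) gives $|u_\pm-l|\le C\bar w$ and $|u_\pm'-l'|\le C\bar w/a$. Applying (1.4) at these two points of $\Gamma_t$, we find
$$|y-l(x)|\le C\bar w+Ca^2 \tag{4.3}$$
on $\overline\Omega_t\cap\{x\le2a\}$. The same holds at the other end, and by (4.1) it holds in between.

Apply (4.3) to the points $(0,0)$ and $(D,0)$. It follows that $|l|\le C\bar w+Ca^2$ on $[0,D]$, and hence $W\le C\bar w+CW^2$. By Lemma 4.2, $\bar w\ge cW$.

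On $[\gamma D/2,(1-\gamma/2)D]$, concavity now gives $w\ge c\gamma W$, and (4.1) gives $|u_\pm'|\le CW/\gamma D$. The lemma follows. $\square$

### 4.2. The lifetime of a thin curve

For small $\beta>0$ let $B(\beta)=\int_\beta^1z^{1-1/\alpha}dz$. This is comparable to $\beta^{2-1/\alpha}$ if $\alpha<1/2$, to $\log(1/\beta)$ if $\alpha=1/2$, and to $1$ if $\alpha>1/2$. Put
$$\beta=W/D,\qquad\Theta=D\,\big(W/B(\beta)\big)^\alpha .$$
Then as $\beta\to0$,
$$\frac{\Theta}{W^{1-\alpha}D^{2\alpha}}\approx1\ \text{ if }\alpha<\tfrac12,\qquad\frac{\Theta}{W^{1-\alpha}D^{2\alpha}}\to0\ \text{ if }\alpha\ge\tfrac12. \tag{4.4}$$

**Lemma 4.4.** *There is $\gamma_0\in(0,1/2)$ with the following property. If $t$ is close to $T$ and $D/W$ is large, then $T-t\approx\Theta$. Moreover, for all $t'$ sufficiently close to $T$,*
$$\Omega_{t'}\subset\{\gamma_0D\le x\le(1-\gamma_0)D\} \tag{4.5}$$
*in the coordinates adapted at time $t$.*

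*Proof.* We first construct an inner barrier. Let $E_0$ be the convex body, symmetric in both axes, with curvature $(|\nu_1|+\beta)^{1/\alpha}$. Its horizontal and vertical semi-axes are
$$\int_0^{\pi/2}\frac{\cos\varphi\,d\varphi}{(\sin\varphi+\beta)^{1/\alpha}}\le\frac{CB}\beta,\qquad\int_0^{\pi/2}\frac{\sin\varphi\,d\varphi}{(\sin\varphi+\beta)^{1/\alpha}}\approx B,$$
where $B=B(\beta)$. Let $E$ be the Minkowski sum of $E_0$ and $[-B/\beta,B/\beta]\times\{0\}$. Its support function satisfies
$$h\ge\frac B\beta|\nu_1|+cB|\nu_2|\ge\frac{cB}\beta(|\nu_1|+\beta)\ge\frac{cB}\beta\kappa^\alpha .$$
Hence the dilates $\lambda(t)E$, with $\lambda^\alpha\lambda'=-C\beta/B$, move inward faster than (1.1) requires.

By Lemma 4.3, $\Omega_t$ contains a translate of $(cW/B)E$. Since the inradius tends to zero at $T$, we obtain
$$T-t\ge c\,(W/B)^{1+\alpha}B/\beta=:2c_1\Theta .$$

For an outer barrier we use the translating solution with $\kappa^\alpha=-\nu_1$ (see [20]), extended by two horizontal half-lines when $\alpha>1$. It moves to the right with unit speed. Place its tip at the origin. The points with $-\nu_1=\sin\beta'$ are then
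$$x=\int_{\beta'}^{\pi/2}\cos\varphi\,(\sin\varphi)^{-1/\alpha}d\varphi,\qquad y=\pm\int_{\beta'}^{\pi/2}(\sin\varphi)^{1-1/\alpha}d\varphi .$$
So the translator encloses the half-strip $\{x\ge CB(\beta')/\beta',\ |y|\le cB(\beta')\}$.

Take $\beta'=N\beta$, with $N$ large, and dilate by $CW/B(\beta')$. We obtain a translator which encloses $\Omega_t$ and has its tip at $x=-CD/N$. In time $c_1\Theta$ it advances by at least
$$cD\big(B(N\beta)/B(\beta)\big)^\alpha\ge cD\,N^{\min(2\alpha-1,\,0)},$$
provided $\beta$ is small depending on $N$. Since $2\alpha-1>-1$, we can fix $N$ so that the tip ends at $x\ge\gamma_0D$, for some $\gamma_0>0$.

The same argument applies at the other end, and (4.5) follows. Finally, $\Omega_{t'}$ stays in $\{|y|\le W\}$, so the barrier can be applied repeatedly. After at most $1/\gamma_0+1$ applications nothing is left. Hence $T-t\le C\Theta$. $\square$

**Corollary 4.1.** *As $t\to T$, the curve $\Gamma_t$ shrinks to a point $O$.*

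*Proof.* The convex hulls are nested. If $D(t)$ had a positive limit, then $D/W\to\infty$ by Lemma 4.2. But (4.5) would then give $\lim D\le(1-2\gamma_0)\lim D$. $\square$

### 4.3. Persistence of the width

We can now carry out Wang's iteration.

**Lemma 4.5.** *If $\alpha\ge1/2$, then $\liminf_{t\to T}D/W<\infty$.*

*Proof.* Suppose $D/W\to\infty$. Given $N>1$, choose $t_j$ with $D(t_j)=N^{-j}$.

*Claim:* there is $c_2>0$, independent of $N$, such that $W(t_{j+1})\ge c_2W(t_j)$ for all large $j$.

The lemma follows from the claim. Indeed, if $N\geq2/c_2$, the ratio $D/W$ is at least halved at each step, which is a contradiction.

To prove the claim, write $D,W,\Theta$ for the values at $t_j$. Use the coordinates adapted at $t_j$, translated horizontally so that $O$ lies on $\{x=0\}$. By (4.5) and Lemma 4.3,
$$[-c_0D,c_0D]\times[y_0,y_0+c_0W]\subset\Omega_{t_j},\qquad c_0=c_{\gamma_0}.$$

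Let $R=\min(c_0,\gamma_0/4N)\,D$, and let $t\in[t_j,t_{j+1}]$. By (4.5) at time $t$, the chosen diameter of $\Omega_t$ extends at least $\gamma_0D/N$ to each side of the projection of $O$. It lies in $\{|y|\le W\}$, so it is nearly horizontal when $j$ is large. Hence the projection of $\Omega_t$ to the $x$-axis contains $[-2R,2R]$. By Lemma 4.1, $\Gamma_t$ consists of two graphs $u_-<u_+$ over $[-R,R]$.

For large $j$, the function
$$y_0+c_0W-\frac{3Wx^2}{R^2}-2\Big(\frac{6W}{R^2}\Big)^\alpha(t-t_j)$$
is a strict subsolution of (1.2) on $[-R,R]$. It lies below $u_+$ when $t=t_j$ and when $|x|=R$, and therefore throughout. A reflected barrier applies to $u_-$.

Since $t_{j+1}-t_j\le C\Theta$, we conclude from (4.4) that
$$w(0,t_{j+1})\ge c_0W-C_NW\frac{\Theta}{W^{1-\alpha}D^{2\alpha}}\ge\frac{c_0}2W$$
for large $j$. This vertical chord is nearly perpendicular to the diameter at $t_{j+1}$. So the claim holds with $c_2=c_0/8$. $\square$

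## 5. Proof of Theorem 1.1

We use the following results of Andrews [2,3] on convex curves. For $\alpha=1/3$ see also [1,18].

**Proposition 5.1.** *Let $\mathcal K$ be a compact convex set with nonempty interior. There is a convex solution of (1.1) which tends to $\partial\mathcal K$ in the Hausdorff distance as $t\to0$, and which shrinks to a point in finite time. If $\alpha\le1$, it is smooth and strictly convex for $t>0$. After rescaling about the final point, it converges to a circle if $\alpha>1/3$, and to an ellipse if $\alpha=1/3$.*

In particular, for every $\alpha>0$ the final point is an interior point of $\mathcal K$.

*Proof of Theorem 1.1.* If $\Gamma_{t_0}$ is convex, comparison with dilates shows that from then on the solution coincides with that of Proposition 5.1. We therefore assume, for a contradiction, that every $\Gamma_t$ has a point of negative curvature.

*Step 1.* We show that $D/W\to\infty$.

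Letting $t_1\to T$ in Lemma 3.1, and using Corollary 4.1, we get
$$\min_{\Gamma_t}\,(X-O)\cdot\nu\le0\qquad\forall\ t\in(0,T). \tag{5.1}$$
Suppose $D/W$ is bounded along a sequence $t_j\to T$. After passing to a subsequence, the convex hulls of $\Omega^j=(\Omega_{t_j}-O)/D(t_j)$ converge to a convex set $\mathcal K$ with nonempty interior.

If $z\notin\Omega^j$, apply (1.4) at the boundary point nearest to $z$. This shows that $\Omega^j$ lies within distance $CD(t_j)$ of a half-plane having $z$ on its boundary. Hence every compact subset of the interior of $\mathcal K$ lies in $\Omega^j$ for large $j$.

Let $O'$ and $T'$ be the final point and final time of $\mathcal K$. Let $\mathcal K^\pm$ be the dilates of $\mathcal K$ about $O'$ by the factors $1\pm\eta$. Then $\mathcal K^-\subset\Omega^j\subset\mathcal K^+$ for large $j$. So the evolution of $\Omega^j$ lasts for time at least $(1-\eta)^{1+\alpha}T'$, and it stays inside the evolution of $\mathcal K^+$. Its closed convex hull always contains the origin. Letting $\eta\to0$, we conclude that $O'$ is the origin.

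Thus $\Omega_{t_j}$ contains a disc with centre $O$ and radius $c'D(t_j)$, where $c'>0$ is independent of $j$. By (1.4),
$$(X-O)\cdot\nu\ge c'D-CD^2>0\quad\text{on }\Gamma_{t_j}$$
for large $j$. This contradicts (5.1).

When $\alpha\ge1/2$, Step 1 contradicts Lemma 4.5, and the theorem is proved. In the remaining steps we assume $\alpha<1/2$.

*Step 2.* Let $\Lambda(t)$ be the length of $\{\kappa<0\}\subset\Gamma_t$. We show that, near $T$,
$$\Lambda(t)^2\le C(T-t). \tag{5.2}$$

By (1.4), $\kappa\ge-1/r_0$, and so $\int|\kappa|\,ds\le C$. The first variation formula, applied to the vector field $(X-z)/\max(|X-z|,\rho)$, then shows that the length of $\Gamma_t$ in any disc $B_\rho(z)$ is at most $C\rho$.

Fix $t_0$ with $T-t_0<\delta$ and $D(t_0)<\delta$. Cover the unit circle by finitely many arcs of length $\delta/2$. Consider those arcs which contain the normal at a point of negative curvature at some time in $[t_0,T)$. For each of them fix one such point $q_i$, and put $\kappa_0=\min_i|\kappa(q_i)|>0$.

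Now let $t$ be close to $T$, and let $J$ be as in (4.2).

Case 1: one of the two graphs over $J$ has a point of negative curvature. Its normal is within $\delta/2$ of some $\nu(q_i)$. Apply Theorem 1.2 to $q_i$ and to the points of the opposite graph. It shows that $\kappa\ge\kappa_0$ on the whole of that graph, so $W\ge cD^2$. By Lemma 4.4 and (4.4),
$$T-t\ge cW^{1-\alpha}D^{2\alpha}\ge cD^2\ge c\Lambda^2 .$$

Case 2: both graphs have $\kappa\ge0$. Then $\{\kappa<0\}$ lies in two discs of radius $CW$, and
$$T-t\ge cW^{1+\alpha}\ge cW^2\ge c\Lambda^2 .$$
This proves (5.2).

*Step 3.* We show that (5.2) is impossible. Let $k=\max(-\kappa,0)$ and $m(t)=\max_{\Gamma_t}k$. Then $0<m\le1/r_0$. Where $k>0$, the solution is smooth and
$$k_t=(k^\alpha)_{ss}+k^{2+\alpha}.$$
Hence $m'\le Cm$, and $m$ has a limit $m_*$ as $t\to T$.

We use a logarithmic test function, following Moser [15]. Suppose $m<M\le C$ on an interval $[t_1,t_2]$ close to $T$, and put
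$$f=\Big(\log\frac{3M}{4(M-k)}\Big)_+ .$$
This function vanishes where $k\le M/4$. Suppose also that $F_1\le\max_{\Gamma_t}f\le F_2$ on $[t_1,t_2]$. Integrating by parts, and using $k^{\alpha-1}\ge M^{\alpha-1}$, we get
$$\frac d{dt}\int f^2ds\le-2\alpha M^{\alpha-1}\int(1+f)f_s^2\,ds+C\Lambda F_2e^{F_2}.$$
The function $f$ vanishes somewhere, and it is supported in a set of length $\Lambda$. So
$$\int ff_s^2\,ds\ge\frac{4F_1^3}{9\Lambda},\qquad\int f^2ds\le F_2^2\Lambda .$$
Integrating in time and using (5.2), we obtain
$$(t_2-t_1)F_1^3\le CM^{1-\alpha}(T-t_1)\big[F_2^2+(t_2-t_1)F_2e^{F_2}\big]. \tag{5.3}$$

Suppose first that $m_*>0$. Put
$$\eta=T-t_1+\sup_{t\ge t_1}|m(t)-m_*|,\qquad M=m_*+2\eta .$$
We may take $F_2=\log(3M/4\eta)$ and $F_1=F_2-\log3$. Since $(T-t_1)e^{F_2}\le C$, letting $t_2\to T$ in (5.3) gives $F_1^3\le CF_2^2$. This is false for $t_1$ close to $T$, because $F_2\to\infty$.

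So $m_*=0$. Let $t_j$ be the last time at which $m=2^{-j}$. As $m$ is positive and continuous, $t_j\to T$. On $[t_j,t_{j+1}]$ we have $m\le2^{-j}$. For large $j$ we also have $m\ge\frac25\,2^{-j}$ there, because $m'\le Cm$.

Apply (5.3) on this interval, with $M=\frac65\,2^{-j}$, $F_1=\log\frac98$ and $F_2=\log\frac92$. We get
$$T-t_{j+1}\ge\big(1-C\,2^{-(1-\alpha)j}\big)(T-t_j).$$
The errors are summable, so $T-t_j$ has a positive limit. This contradiction completes the proof. $\square$

## 6. Applications to limiting shapes

*Proof of Corollary 1.1.* By Theorem 1.1, $\Omega_{t_0}$ is convex for some $t_0<T$. Apply Proposition 5.1 to its closure. $\square$

Theorem 1.1 also excludes non-convex solitons of any kind, including those which rotate or shear as they shrink.

**Corollary 6.1.** *If $\Gamma_t$ is an affine image of $\Gamma_0$ for a sequence of times tending to $T$, then $\Gamma_0$ is convex.*

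*Proof.* The curves are convex near $T$, and invertible affine maps preserve convexity. $\square$

We end with two questions. The proof of Theorem 1.2 uses the invariance of (1.1) under translations, rotations and scaling. Does Theorem 1.1 hold for anisotropic speeds $b(\nu)\Phi(\kappa)$, with $b$ positive and even? And does an embedded solution of (1.1) on a closed surface either shrink to a point or exist for all time?
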